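\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cP{\mathcal{P}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Local connectivity in every degree]{Local connectivity of the connectedness locus in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC_d$ be the set of monic and centered polynomials of degree $d$ with connected Julia set. Yoccoz proved that the Mandelbrot set $\cC_2$ is locally connected at every parameter which is at most finitely renormalizable, while Lavaurs proved that $\cC_3$ is not locally connected. We show that, in every degree, $\cC_d$ is locally connected at each polynomial which is at most finitely renormalizable and has no indifferent cycle. At such a point $\cC_d$ is even locally contractible in the sense of shape. At an infinitely renormalizable polynomial with all cycles repelling, the same conclusions hold unless the polynomial lies in a nondegenerate continuum of polynomials with the same rational lamination. The proof uses no parameter puzzle. It approximates the discontinuous stretching action by a flow which contracts the critical heights.
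\end{abstract}


\maketitle

\thispagestyle{empty}

\section{Introduction}

This article concerns the local topology of the {\em connectedness locus}
$$\cC_d=\{f\in\cP_d: \mbox{ the Julia set } J(f) \mbox{ is connected}\}$$
in the space $\cP_d\simeq\C^{d-1}$ of monic and centered polynomials of degree $d\geq 2$. It is the compact set on which the escape rates, or {\em heights}, of all critical points vanish. Branner and Hubbard \cite{BH1} studied its complement by means of {\em stretching}, a quasiconformal deformation of the basin of infinity which multiplies the critical heights by a common factor. Stretching is discontinuous in general. DeMarco and Pilgrim \cite{DP} showed that it becomes continuous on several natural quotients of the space of polynomials, and that it makes each quotient a cone.

In all of these quotients, the whole of $\cC_d$ is collapsed to the vertex. Our aim is to use stretching to recover some of the topology that is lost there.

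\subsection{Local connectivity}
As in \cite{Mi}, a space is {\em locally connected at} a point if the point has arbitrarily small connected neighborhoods, which need not be open. The Mandelbrot set $\cC_2$ is conjectured to be locally connected everywhere. Yoccoz proved this at the parameters which are at most finitely renormalizable \cite{Hu}, and Avila, Kahn, Lyubich and Shen obtained the analogous result for $z^d+c$ \cite{AKLS}. With two free critical points the conjecture has no direct analog: Lavaurs used parabolic implosion to show that $\cC_3$ is not locally connected \cite{La}; see also \cite{EY}.

Call $f\in\cC_d$ a {\em Yoccoz polynomial} if it is at most finitely renormalizable and has no indifferent cycle. Attracting cycles and multiple critical points are allowed. Our main result is that Yoccoz's theorem survives in every degree.

\begin{theorem}\label{thm:lc}
For every $d\geq 2$, the connectedness locus $\cC_d$ is locally connected at every Yoccoz polynomial.
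\end{theorem}

The statement passes to the moduli space, which is a quotient of $\cP_d$ by a finite group. Dujardin and Favre \cite{DF} proved that, for almost every polynomial with respect to the bifurcation measure, all cycles are repelling and each critical orbit is dense in the Julia set. Such a polynomial is not infinitely renormalizable, so we obtain:

\begin{cor}
The set $\cC_d$ is locally connected at almost every point with respect to the bifurcation measure.
\end{cor}

\subsection{Local shape}
A locally connected full continuum in the plane is locally contractible. In higher dimensions, local connectivity is only the first of many conditions. The global result is that $\cC_d$ is {\em cell-like}, that is, contractible in each of its neighborhoods \cite{BH1, La}. We prove a local version.

\begin{theorem}\label{thm:shape}
Let $f$ be a Yoccoz polynomial. Every bounded neighborhood $U$ of $f$ in $\cP_d$ contains a neighborhood $V$ of $f$ such that $\cC_d\cap V$ is null-homotopic in every open set containing $\cC_d\cap\overline U$.
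\end{theorem}

\subsection{Stretching rays}
Write $s\cdot g$ for the result of stretching $g$ by the factor $s>0$. The {\em stretching ray} of $g\notin\cC_d$ is the curve $s\mapsto s\cdot g$. It approaches $\cC_d$ as $s\to0$, but it need not land \cite{KN}. At a Yoccoz polynomial, stretching is continuous uniformly in the factor.

\begin{theorem}\label{thm:rays}
Let $f$ be a Yoccoz polynomial. If $g_n\to f$ in $\cP_d$ and $0<s_n\leq1$, then $s_n\cdot g_n\to f$. In particular, every stretching ray which accumulates on $f$ lands at $f$.
\end{theorem}

\subsection{Infinitely renormalizable polynomials}
The {\em rational lamination} $\lambda(f)$ of $f\in\cC_d$ records which external rays of rational angle land together. In degree $2$, local connectivity at the remaining parameters would follow from combinatorial rigidity. We prove the same implication in every degree.

\begin{theorem}\label{thm:dichotomy}
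Suppose that all cycles of $f\in\cC_d$ are repelling. Then at least one of the following holds.
\begin{enumerate}
\item The conclusions of Theorems \ref{thm:lc}, \ref{thm:shape} and \ref{thm:rays} hold at $f$.
\item There is a nondegenerate continuum in $\cC_d$ containing $f$, all of whose points have only repelling cycles and have rational lamination $\lambda(f)$.
\end{enumerate}
\end{theorem}

Combinatorial rigidity can fail for cubic polynomials \cite{He}, and we do not decide when the second alternative occurs. We also prove nothing at polynomials with an indifferent cycle.

\subsection{The method and earlier work}
Yoccoz's argument has two halves. The parameter puzzle pieces about $f$ shrink to a point, and each piece meets $\cC_2$ in a connected set. The first half is a rigidity statement. Kozlovski and van Strien proved rigidity for Yoccoz polynomials of every degree \cite{KS}, and we use their theorem. The second half rests on plane topology. We know of no earlier substitute for it when the parameter space has dimension greater than one.

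Our substitute is a family of retractions. In \S\ref{sec:flow} we approximate stretching by the flow of a smooth vector field on $\cP_d$. This flow pushes a small ball about $f$ into any prescribed neighborhood of $\cC_d$. The approximation by partitions of unity is borrowed from the theory of differential inclusions \cite{AC}. Its limits can deform the filled Julia set, but they are correct on the basin of infinity; the corresponding fact for limits of stretching conjugacies underlies the continuity result of \cite{DP}.

It remains to show that the flow cannot carry points of a small ball far from $f$. In \S\S\ref{sec:cuts}--\ref{sec:limits} we show that any limit of such points has the combinatorics of $f$. The main difficulty is to prevent parabolic cycles from forming in the limit. For limits of polynomials all of whose critical points escape, and with all cycles of $f$ repelling, this goes back to Kiwi's theorem on combinatorial continuity \cite{Ki2}. We need it for arbitrary nearby polynomials, and we give a direct proof.

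\bigskip\section{Polynomials}\label{sec:poly}

In this section we fix notation and state the two results on dynamical planes that we use.

\subsection{Notation}
For $g\in\cP_d$, let $K(g)$ be the filled Julia set and $X(g)$ the basin of infinity. Let $A(g)$ be the union of the basins of the attracting cycles in $\C$. The set of pairs $(g,z)$ with $z\in A(g)$ is open. The escape rate and the maximal critical height are
$$G_g(z)=\lim_{n\to\infty}d^{-n}\log^+|g^n(z)|,\qquad M(g)=\max\{G_g(c):g'(c)=0\}.$$
The function $M$ is continuous and proper on $\cP_d$, and $\cC_d=\{M=0\}$ \cite{BH1}. We write $B(f,\eps)$ for Euclidean balls in $\cP_d$.

The B\"ottcher coordinate $\phi_g$, tangent to the identity at infinity, is defined on $\{G_g>M(g)\}$ and is holomorphic in $(g,z)$. An external ray of $g$ is {\em smooth} if it continues down to height $0$ without meeting an iterated preimage of a critical point. All rays are smooth when $g\in\cC_d$. Throughout, ``preperiodic'' includes ``periodic''. If $g\in\cC_d$, then every repelling or parabolic periodic point, and each of its iterated preimages, is the landing point of a finite and nonzero number of rays, all rational \cite[\S18]{Mi}.

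\subsection{Renormalization and rigidity}
A {\em little Julia set} of $f$ is the Julia set of a polynomial-like restriction of an iterate of $f$, of degree at least two, when that Julia set is connected. We say that $f$ is {\em infinitely renormalizable} if, for every $N$, it has a little Julia set containing no periodic point of period at most $N$. Otherwise it is {\em at most finitely renormalizable}. This agrees with the usual notion. Indeed, a given cycle meets only finitely many levels of an infinite nest of renormalizations, and the converse follows from part (1) of the next theorem.

\begin{theorem}[Kozlovski--van Strien \cite{KS}; see also \cite{CDKS}]\label{th:KS}
Let $f$ be a Yoccoz polynomial.
\begin{enumerate}
\item The Julia set is locally connected. There is a finite union $P$ of repelling cycles such that every nondegenerate continuum in $J(f)$ contains an iterated preimage of a point of $P$.
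\item The Julia set carries no invariant line field.
\item Every Yoccoz polynomial which is topologically conjugate to $f$ is quasiconformally conjugate to $f$.
\end{enumerate}
\end{theorem}

Part (1) expresses the shrinking of the puzzle pieces to points. It implies that the bounded Fatou components of $f$ are Jordan domains, and that only finitely many have diameter greater than any given positive number. We use rigidity in the following weak form.

\begin{lemma}\label{finite}
Let $f$ be a Yoccoz polynomial. Only finitely many Yoccoz polynomials $f_1\in\cP_d$ are conjugate to $f$ by a homeomorphism $H_1$ of $\C$ which is conformal on the Fatou set and tangent to the identity at infinity.
\end{lemma}

\proof
Choose a quasiconformal conjugacy $Q_1$ from $f$ to $f_1$. The homeomorphism $Q_1^{-1}\circ H_1$ commutes with $f$. It therefore acts on the circle of prime ends of $X(f)$ as a rotation by a multiple of $1/(d-1)$, and this rotation determines its restriction to $J(f)$.

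Suppose that $f_1$ and $f_2$ give the same rotation. Then $H_2\circ H_1^{-1}$ agrees with $Q_2\circ Q_1^{-1}$ on $J(f_1)$ and is conformal elsewhere. By the gluing lemma \cite[Lemma 2]{DH} it is quasiconformal, and by Theorem \ref{th:KS}(2) it is conformal. So it is a translation. Both polynomials are centered, so $f_1=f_2$.
\qed

\subsection{The dendrite model}
The following result is needed only for Theorem \ref{thm:dichotomy}.

\begin{theorem}[Kiwi \cite{Ki1}]\label{th:Kiwi}
Suppose that all cycles of $f\in\cC_d$ are repelling. There is a continuous surjection with connected fibers from $J(f)$ onto a dendrite $Y$, which semiconjugates $f$ to a finite-to-one map $F:Y\to Y$. The map $F$ is locally injective away from finitely many critical points. The fiber over each preperiodic point of $F$ is a single point, and the preperiodic points are dense in every arc of $Y$.
\end{theorem}

Here $Y$ is the quotient of the circle by the real lamination of $f$.

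\bigskip\section{A continuous substitute for stretching}\label{sec:flow}

In this section we approximate stretching by a flow, and we reduce the main theorems to a statement about limits. Nothing is assumed here about the dynamics.

\subsection{Stretches}
We enlarge the usual notion by giving up control on the Julia set. Say that $\tilde g\in\cP_d$ is {\em a stretch of $g$ by the factor $s>0$} if there is a homeomorphism $h$ of $\C$ such that $h\circ g=\tilde g\circ h$, the map $h$ is conformal on $A(g)$, and
\begin{equation}\label{radial}
\phi_{\tilde g}(h(z))=\phi_g(z)\,|\phi_g(z)|^{s-1}
\end{equation}
near infinity. Then $G_{\tilde g}\circ h=s\,G_g$, so $M(\tilde g)=sM(g)$. The map $h$ sends each smooth ray of $g$ to the smooth ray of $\tilde g$ with the same angle. Its inverse exhibits $g$ as a stretch of $\tilde g$.

Branner and Hubbard \cite{BH1} construct, for each $g\in\cP_d$ and each complex $u$ with $\Re u>0$, a polynomial $g_u\in\cP_d$ and a quasiconformal conjugacy $h_u$ from $g$ to $g_u$. The map $h_u$ is conformal on the interior of $K(g)$ and satisfies (\ref{radial}) with $u$ in place of $s$. Both $g_u$ and $h_u(z)$ are holomorphic in $u$, and $h_1$ is the identity. For real $s$, the polynomial $s\cdot g=g_s$ is a stretch of $g$. Set
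$$\xi_g=-\frac{\partial g_u}{\partial u}\Big|_{u=1},\qquad v_g=-\frac{\partial h_u}{\partial u}\Big|_{u=1}.$$
Thus $\xi_g$ is a tangent vector to $\cP_d$, and $v_g$ is a vector field on $\C$. We do not claim that they depend continuously on $g$.

\begin{lemma}\label{fields}
Let $L\subset\cP_d$ be compact. There is $R_0$ such that the following hold for all $g\in L$.
\begin{enumerate}
\item $\xi_g=v_g\circ g-g'\,v_g$ on $\C$.
\item For $|z|\geq R_0$, we have
$$D_g\log\phi_g(z)\,\xi_g+(\log\phi_g)'(z)\,v_g(z)=-G_g(z),$$
where $D_g$ is the derivative in the parameter.
\item $v_g$ is holomorphic on $A(g)$.
\item The vectors $\xi_g$ are bounded. On each bounded subset of $\C$, the fields $v_g$ are bounded and satisfy
$$|v_g(z)-v_g(w)|\leq C\,|z-w|\,\big(1+\big|\log|z-w|\big|\big).$$
For $|z|\geq R_0$, we have $|v_g(z)|\leq C|z|\log|z|$. All bounds are uniform in $g\in L$.
\end{enumerate}
\end{lemma}

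\proof
Parts (1) and (2) are the derivatives of $g_u\circ h_u=h_u\circ g$ and of (\ref{radial}). Part (3) holds because $h_u(z)$ is holomorphic in $(u,z)$ for $z\in A(g)$.

For $|u-1|\leq1/2$ we have $G_{g_u}\circ h_u\leq2G_g$. So $g_u$ stays in a fixed compact set, and $h_u$ is uniformly bounded on bounded sets. Cauchy's estimate now bounds $\xi_g$ and $v_g$. For distinct $z,w$ in a bounded set and a suitable constant $C$, the function
$$u\mapsto \log\frac{C}{h_u(z)-h_u(w)}$$
is holomorphic with positive real part on this disk. Its derivative at $u=1$ is therefore at most $4\log(C/|z-w|)$ in modulus, which gives the modulus of continuity. The bound at infinity follows from (2).
\qed

\subsection{The approximate flow}

\begin{prop}\label{flow}
Let $Z\subset\cP_d$ be compact, and let $T,\eps>0$. There is a continuous map
$$\Phi:Z\times[0,T]\to\cP_d,\qquad \Phi(g,0)=g,$$
with the following property. For every $(g,t)$ there is $(g_1,t_1)\in Z\times[0,T]$, within $\eps$ of $(g,t)$, such that $\Phi(g,t)$ is within $\eps$ of a stretch of $g_1$ by the factor $e^{-t_1}$.
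\end{prop}

\proof
Let $R=\max_ZM$ and $L=\{M\leq R+1\}$. For each $k\geq1$, choose finitely many points $p_i\in L$ and smooth functions $\chi_i\geq0$ with sum $1$ on $L$, such that $\chi_i$ is supported in $B(p_i,1/k)$. Put
$$\xi^k(g)=\sum_i\chi_i(g)\,\xi_{p_i},\qquad v^k(g,z)=\sum_i\chi_i(g)\,v_{p_i}(z).$$
These satisfy the bounds of Lemma \ref{fields}(4). The identities (1) and (2) of that lemma are linear in the pair $(\xi,v)$, and the fields $v_{p_i}$ are equicontinuous. So these identities hold for $\xi^k(g)$ and $v^k(g,\cdot)$ up to an error which tends to $0$ as $k\to\infty$, uniformly for $g\in L$ and bounded $z$.

Let $g_k(t)$, for $0\leq t\leq t_k\leq T$, be a trajectory of $\xi^k$ which starts in $Z$ and stays in $L$. Pass to a subsequence so that $t_k\to t_\infty$ and the trajectories converge uniformly to a path $g(t)$. We claim that $g(t)$ is a stretch of $g(0)$ by the factor $e^{-t}$, for $0\leq t\leq t_\infty$.

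Let $h_{k,t}$ be the flow of the equation $\dot z=v^k(g_k(t),z)$. By Lemma \ref{fields}(4) and Osgood's uniqueness theorem, each $h_{k,t}$ is a homeomorphism of $\C$. These maps and their inverses are uniformly bounded and equicontinuous on bounded sets. Passing to a further subsequence, we may assume that $h_{k,t}(z)\to h_t(z)$ locally uniformly in $(t,z)$, where each $h_t$ is a homeomorphism. We check the three required properties of $h_t$.

First fix $z\in\C$, and set
$$a(t)=g_k(t)\big(h_{k,t}(z)\big),\qquad b(t)=h_{k,t}\big(g_k(0)(z)\big).$$
Then $a(0)=b(0)$ and $\dot b=v^k(g_k(t),b)$. Identity (1) gives $\dot a=v^k(g_k(t),a)+o(1)$. The common modulus of continuity satisfies Osgood's condition, so $a-b\to0$ as $k\to\infty$. Hence $g(t)\circ h_t=h_t\circ g(0)$.

Next, for $|z|$ large, identity (2) shows that $w(t)=\log\phi_{g_k(t)}(h_{k,t}(z))$ satisfies $\dot w=-\Re w+o(1)$. In the limit we obtain (\ref{radial}) with $s=e^{-t}$.

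Finally, let $D$ be a closed disk in $A(g(0))$. Since $h_t$ is a conjugacy, the pairs $(g(t),h_t(z))$ with $z\in D$ form a compact subset of the open set $\{(g,z):z\in A(g)\}$. So for large $k$, every field $v_{p_i}$ which contributes to $v^k(g_k(t),\cdot)$ is holomorphic near $h_{k,t}(D)$. Thus $h_{k,t}$ and its limit $h_t$ are holomorphic in the interior of $D$. This proves the claim.

The claim gives $M(g(t_\infty))\leq R$. Consequently, for large $k$, no trajectory of $\xi^k$ starting in $Z$ reaches the boundary of $L$ by time $T$. Let $\Phi_k$ be the flow of $\xi^k$ on $Z\times[0,T]$. If the stated property failed for infinitely many $\Phi_k$, the offending trajectories would contradict the claim. So we may take $\Phi=\Phi_k$ with $k$ large.
\qed

\subsection{Retractions}
Say that $f,\tilde f\in\cC_d$ are {\em related} if there are sequences $g_n\to f$ and $\tilde g_n\to\tilde f$ in $\cP_d$ such that each $\tilde g_n$ is a stretch of $g_n$. The factors are arbitrary, so the relation is symmetric. Call $f$ {\em anchored} if no nondegenerate continuum containing $f$ consists of polynomials related to $f$.

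\begin{prop}\label{retract}
Let $f\in\cC_d$ be anchored. For every $\eps>0$ there is $\delta\in(0,\eps)$ with the following property. For every $\eta>0$, there is a continuous map
$$r_\eta:\overline B(f,\delta)\to B(f,\eps)\cap\{M<\eta\}$$
which fixes every point of $\cC_d\cap\overline B(f,\delta)$.
\end{prop}

\proof
Suppose that this fails for some $\eps$. Then for each large $n$ there is $\eta>0$ for which no such map exists on $Z=\overline B(f,1/n)$. Define
$$\tau(g)=\log^+\big(2M(g)/\eta\big),$$
and choose $T>\max_Z\tau$. Take $\Phi$ from Proposition \ref{flow}, with an accuracy better than $1/n$ and so fine that
$$|M(\Phi(g,t))-e^{-t}M(g)|<\eta/2$$
on $Z\times[0,T]$. The map $r(g)=\Phi(g,\tau(g))$ is continuous, fixes $\cC_d\cap Z$, and takes values in $\{M<\eta\}$. So its image is not contained in $B(f,\eps)$.

Hence some path $t\mapsto\Phi(g,t)$ runs from $Z$ to $\partial B(f,\eps)$. Let $\Lambda_n$ be its image, up to the first time it reaches this sphere. Every point of $\Lambda_n$ is within $1/n$ of a stretch, by a factor at most $1$, of a polynomial in $\overline B(f,1/n)$. A Hausdorff limit of the $\Lambda_n$ is a continuum joining $f$ to $\partial B(f,\eps)$. It lies in $\cC_d$, and all of its points are related to $f$. This is a contradiction.
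\qed

\bigskip\section{Cuts}\label{sec:cuts}

In this section we construct curves which separate points of a Julia set and persist under perturbation. We must be able to choose them so as to avoid any given finite set of cycles.

\subsection{Tails}
Let $f\in\cC_d$. A {\em tail} of $f$ is a curve $\gamma:(-\infty,0]\to X(f)\cup A(f)$ which approaches $J(f)$ as $t\to-\infty$ and satisfies
\begin{equation}\label{tail}
f^{k+q}(\gamma(t-1))=f^k(\gamma(t)),\qquad t\leq0,
\end{equation}
for some $k\geq0$ and $q\geq1$. It is {\em periodic} if we can take $k=0$. The only tails in $X(f)$ that we use are the lower ends of rational rays, parametrized by a multiple of $\log G_f$.

Every tail lands at a point which is eventually mapped to a repelling or parabolic cycle. For rays this is \cite[Theorem 18.10]{Mi}. The same proof applies in $A(f)$, after one deletes from the basin a forward-invariant compact set containing its postcritical points.

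If $f$ is a Yoccoz polynomial, then the return map of each periodic bounded Fatou component $U$ is conjugate on $\overline U$ to a Blaschke product which is expanding on the circle. So the periodic points are dense in $\partial U$, as are the iterated preimages in $\partial U$ of any one of them. Each of these points is the landing point of a tail in $U$, and these tails pull back to the preperiodic components.

The next lemma is the usual stability of landing; compare \cite[Appendix B]{GM}.

\begin{lemma}\label{stable}
Let $\gamma$ be a tail of $f$ landing at an eventually repelling point $z$, and let $f_n\to f$ in $\cP_d$.
\begin{enumerate}
\item Suppose that curves $\gamma_n$ satisfy (\ref{tail}) for $f_n$ and converge to $\gamma$ uniformly on compact sets. Then they converge uniformly on $(-\infty,0]$.
\item Suppose that the orbit of $z$ contains no critical point. Then, after shortening $\gamma$, such curves $\gamma_n$ exist for large $n$, and they land at the continuation of $z$ as a preperiodic point of $f_n$. If $\gamma$ lies in $A(f)$, we can take $\gamma_n$ in $A(f_n)$. If $\gamma$ is the end of a ray, then the ray of $f_n$ with the same angle is smooth, and we can take $\gamma_n$ to be its end.
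\end{enumerate}
\end{lemma}

\proof
Suppose first that $k=0$. Let $D$ be a small disk about $z$. For large $n$, a branch $\psi_n$ of $f_n^{-q}$ maps $D$ into itself and contracts it to the continuation of $z$. Choose $t_0$ with $\gamma(t)\in D$ for $t\leq t_0$. In the setting of (1), for large $n$ we have $\gamma_n([t_0-1,t_0])\subset D$ and $\gamma_n(t_0-1)=\psi_n(\gamma_n(t_0))$. By uniqueness of lifts, $\gamma_n(t-1)=\psi_n(\gamma_n(t))$ for all $t\leq t_0$. As $D$ is arbitrarily small, this proves (1).

For (2), use the same formula to extend a small perturbation of $\gamma|_{[t_0-1,t_0]}$ with matching endpoints. For a ray, the perturbation is supplied by the B\"ottcher coordinate of $f_n$, since $M(f_n)\to0$.

If $k>0$, apply this to $f^k\circ\gamma$. For (1), use that the components of the preimage of a small disk under $f_n^k$ are small. For (2), use that $f_n^k$ is univalent near $z$.
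\qed

\subsection{Separation by cuts}
A {\em cut} of $f$ is a Jordan curve through $\infty$ of one of two kinds:
\begin{itemize}
\item the closure of two rational rays with a common landing point; or
\item the closure of two rational rays landing at distinct points of the boundary of a component $U$ of $A(f)$, together with an arc in $U$ which joins these points and whose two ends are tails.
\end{itemize}
The one or two points where a cut meets $J(f)$ are its {\em vertices}.

\begin{prop}\label{separate}
Let $f\in\cC_d$, and let $E\subset J(f)$ be a finite union of cycles.
\begin{enumerate}
\item If $f$ is a Yoccoz polynomial, there is a finite union of cycles $Q\subset J(f)\setminus E$ with the following property. Any two points of $J(f)$ are separated by infinitely many cuts, with pairwise disjoint sets of vertices, whose vertices all eventually land in $Q$.
\item If all cycles of $f$ are repelling, then any two preperiodic points are separated by infinitely many cuts, with distinct vertices, whose vertices do not eventually land in $E$.
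\end{enumerate}
\end{prop}

We treat the two cases together. In case (1), put $(Y,F)=(K(f),f)$, and call an arc in $Y$ {\em free} if it meets the closure of each bounded Fatou component in at most one point. Free arcs lie in $J(f)$. In case (2), let $(Y,F)$ be given by Theorem \ref{th:Kiwi}, and call every arc free. Arcs are always nondegenerate. The following facts hold in both cases.
\begin{enumerate}
\item[(a)] A free arc is the only arc in $Y$ joining its endpoints. Hence two free arcs which leave a point $p$ into the same component of $Y\setminus\{p\}$ share an initial segment.
\item[(b)] If a free arc has no critical point in its interior, then $F$ maps it homeomorphically onto a free arc.
\item[(c)] If $p$ is a repelling periodic point, then $Y\setminus\{p\}$ has finitely many components, and a local inverse of the return map contracts a neighborhood of $p$ to $p$.
\item[(d)] A preperiodic interior point of a free arc is the vertex of a cut of the first kind which separates the endpoints (in case (2), their fibers).
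\end{enumerate}
For (a) and (b), note that a dendrite contains no Jordan curve, and that every Jordan curve in $K(f)$ lies in the closure of a single bounded Fatou component. Also, if an arc in $K(f)$ has both endpoints in such a closure, then the whole arc lies in it. For (c) and (d), use that the components of the complement of a preperiodic point correspond to the sectors between the rays landing there \cite[Theorem 6.6]{Mc}. In case (2), we identify a periodic point of $F$ with its one-point fiber, and the local contraction descends from $J(f)$ to $Y$.

Given a finite union $P$ of repelling cycles, call a free arc {\em $P$-dense} if the iterated preimages of $P$ are dense in it. For arcs $I$ and $I'$, write $I\to I'$ if a positive iterate of $F$ maps some subarc of $I$ homeomorphically onto $I'$. This relation is transitive.

\begin{lemma}\label{horseshoe}
There is a finite collection of free arcs, each containing a dense set of periodic points, such that every $P$-dense arc $I$ satisfies $I\to I'$ for some $I'$ in the collection.
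\end{lemma}

\proof
Consider the germs of $P$-dense arcs issuing from points of $P$. By (a) and (c) there are finitely many, and $F$ permutes them. By (c), each germ $\sigma$ has a short representative $I_\sigma$ which a local inverse of some iterate of $F$ maps into itself, contracting it to its initial point. So every initial segment $I$ of $I_\sigma$ satisfies $I\to I_\sigma$.

Any $P$-dense arc $I$ has an interior point which is mapped into $P$ by a positive iterate. By (b), this iterate maps a short segment on one side of the point homeomorphically onto a representative of some germ $\sigma$. Therefore $I\to I_\sigma$.

Call $\sigma$ {\em terminal} if $I_\sigma\to I_{\sigma'}$ implies $I_{\sigma'}\to I_\sigma$. Since there are finitely many germs, every $P$-dense arc $I$ satisfies $I\to I_\sigma$ for some terminal $\sigma$. Now let $\sigma$ be terminal, and let $I$ be any subarc of $I_\sigma$. We have $I\to I_{\sigma'}$ for some $\sigma'$, hence $I_\sigma\to I_{\sigma'}$, hence $I\to I_\sigma\supset I$. So $I$ contains a periodic point. The arcs $I_\sigma$ with $\sigma$ terminal form the required collection.
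\qed

\subsection{Proof of Proposition \ref{separate}}
In case (1), take $P$ from Theorem \ref{th:KS}, so that every free arc is $P$-dense. In the interior of each arc of Lemma \ref{horseshoe}, choose a periodic point outside $E$. Choose also a periodic point outside $E$ on the boundary of each periodic bounded Fatou component. Let $Q$ be the union of their cycles. The iterated preimages of $Q$ are then dense in every free arc and in the boundary of every bounded Fatou component.

Join two given points $x,y\in J(f)$ by an arc in $K(f)$. If the arc is free, the conclusion follows from (d). Otherwise its first and last points $x_U$ and $y_U$ in the closure of some bounded Fatou component $U$ are distinct, and they lie on $\partial U$. Choose an iterated preimage of $Q$ in each of the two components of $\partial U\setminus\{x_U,y_U\}$. A cut through $U$ with these vertices separates $x_U$ from $y_U$. It avoids the subarcs from $x$ to $x_U$ and from $y_U$ to $y$, so it separates $x$ from $y$. There are infinitely many disjoint choices of vertices.

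In case (2), the two points have distinct images in $Y$. Consider the arc joining them. Suppose that all preperiodic points in some subarc eventually land in $E$. By Theorem \ref{th:Kiwi}, this subarc is $E$-dense. By Lemma \ref{horseshoe}, it then contains preimages of infinitely many cycles, which is absurd. So the preperiodic points which do not land in $E$ are dense in the arc, and (d) applies.
\qed

\bigskip\section{Limits of stretches}\label{sec:limits}

In this section we show that related polynomials have the same combinatorics.

\begin{theorem}\label{thm:limits}
Let $f,\tilde f\in\cC_d$ be related.
\begin{enumerate}
\item If $f$ is a Yoccoz polynomial, then so is $\tilde f$. The two are conjugate by a homeomorphism of $\C$ which is conformal on the Fatou set and tangent to the identity at infinity.
\item If all cycles of $f$ are repelling, then so are all cycles of $\tilde f$, and $\lambda(\tilde f)=\lambda(f)$.
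\end{enumerate}
\end{theorem}

Assume that $f$ satisfies one of these two hypotheses. Fix sequences $g_n\to f$ and $\tilde g_n\to\tilde f$, with conjugacies $h_n$ exhibiting $\tilde g_n$ as a stretch of $g_n$. We pass to subsequences freely. The maps $h_n$ need not be equicontinuous near the Julia sets.

\subsection{Attracting basins}\label{basins}
On each compact subset of $A(f)$, the maps $h_n$ are eventually holomorphic and uniformly bounded. So we may assume that $h_n\to h$ locally uniformly on $A(f)$, where $h\circ f=\tilde f\circ h$. The maps $h_n$ preserve the multipliers of attracting cycles. Hence $h$ sends attracting cycles to attracting cycles, and it maps $A(f)$ into $A(\tilde f)$. In the same way, the inverses $h_n^{-1}$ converge to a holomorphic map from $A(\tilde f)$ into $A(f)$. The two limits are mutually inverse, so
$$h:A(f)\to A(\tilde f)$$
is a conformal conjugacy. In case (2), both sets are empty.

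\subsection{Transporting cuts}\label{transport}
To each tail $\gamma$ of $f$ we associate a tail $\tilde\gamma$ of $\tilde f$. If $\gamma$ is the end of a ray, then $\tilde\gamma$ is the end of the ray of $\tilde f$ with the same angle. If $\gamma$ lies in $A(f)$, then $\tilde\gamma=h\circ\gamma$.

Let $E$ be the union of the cycles in $J(f)$ which contain either a point of a critical orbit, or the landing point of a periodic tail $\gamma$ for which $\tilde\gamma$ lands at a parabolic point.

\begin{lemma}
The set $E$ is finite.
\end{lemma}

\proof
The polynomial $\tilde f$ has finitely many parabolic periodic points, and each receives finitely many rays. Also, $A(f)$ has finitely many periodic components. So it suffices to check that, if tails $\gamma_1$ and $\gamma_2$ in a component $U$ land at distinct points, then so do $\tilde\gamma_1$ and $\tilde\gamma_2$.

Suppose instead that $\tilde\gamma_1$ and $\tilde\gamma_2$ both land at $z$. Take a crosscut of the Jordan domain $U$ whose ends follow $\gamma_1$ and $\gamma_2$. Its image under $h$, together with $z$, is a Jordan curve in $K(\tilde f)$. The domain bounded by this curve lies in the interior of $K(\tilde f)$, and hence in $h(U)$. It is therefore the image of one side of the crosscut. So $h$ tends to $z$ along an arc of $\partial U$, which is impossible for a nonconstant holomorphic map.
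\qed

\medskip
Call a cut $\Gamma$ of $f$ {\em admissible} if none of its vertices eventually lands in $E$. By Lemma \ref{stable}(2), an admissible cut is the uniform limit, in the spherical metric, of closed curves $\Gamma_n$. Each $\Gamma_n$ consists of the closures of the two smooth rays of $g_n$ with the same angles as $\Gamma$ and, for a cut of the second kind, a path in $A(g_n)$ whose ends satisfy (\ref{tail}).

Now consider the closed curves $h_n(\Gamma_n)$. Their external parts are the rays of $\tilde g_n$ with the same angles. Since $M(\tilde g_n)\to0$, these converge to the rays of $\tilde f$ above any positive height. Their internal parts converge on compact parameter sets, by \S\ref{basins}. The limiting tails land at eventually repelling points, by the definition of $E$. So Lemma \ref{stable}(1) applies to each end, and after reparametrization
\begin{equation}\label{limit cut}
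h_n(\Gamma_n)\to\tilde\Gamma\quad\mbox{uniformly}.
\end{equation}
Here $\tilde\Gamma$ is the closed curve formed by the corresponding rays of $\tilde f$ and the image under $h$ of the internal arc. It meets $J(\tilde f)$ only at the landing points of its two rays, which we again call vertices. These are eventually repelling.

For a closed curve on the sphere which may not be simple, we say that it {\em separates} two points if it avoids them and a path between them has odd intersection number with it. This property is preserved by homeomorphisms and by small perturbations.

\begin{lemma}\label{persist}
Suppose that an admissible cut $\Gamma$ separates $x$ from $y$. Let $x_n\to x$ and $y_n\to y$, and suppose that $h_n(x_n)\to\tilde x$ and $h_n(y_n)\to\tilde y$. Then $\tilde\Gamma$ either separates $\tilde x$ from $\tilde y$ or contains one of them.
\end{lemma}

\proof
For large $n$, the curve $\Gamma_n$ separates $x_n$ from $y_n$. So $h_n(\Gamma_n)$ separates their images. Now apply (\ref{limit cut}).
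\qed

\subsection{Periodic points}
The polynomial $f$ has no indifferent cycle. So, for each $q$, the iterate $f^q$ has $d^q$ simple fixed points. For large $n$ the same is true of $g_n^q$, and hence of $\tilde g_n^q$. Along a subsequence, the fixed points of $\tilde g_n^q$ converge to those of $\tilde f^q$, counted with multiplicity. We obtain a surjection $x\mapsto\tilde x$ from the fixed points of $f^q$ onto those of $\tilde f^q$, where $\tilde x=\lim h_n(x_n)$ and $x_n$ is the continuation of $x$. By \S\ref{basins}, the point $\tilde x$ is attracting if and only if $x$ is.

\begin{lemma}\label{no neutral}
The polynomial $\tilde f$ has no indifferent cycle.
\end{lemma}

\proof
Suppose that $z$ is a parabolic periodic point of $\tilde f$. It is a multiple fixed point of some $\tilde f^q$, so $z=\tilde x=\tilde y$ for two distinct repelling fixed points $x$ and $y$ of $f^q$. By Proposition \ref{separate}, an admissible cut $\Gamma$ separates $x$ from $y$. By Lemma \ref{persist}, the point $z$ lies on $\tilde\Gamma$, so it is a vertex. But the vertices are eventually repelling, a contradiction.

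Thus $\tilde f$ has no parabolic cycle. Any periodic point of $\tilde f$ which is not attracting has the form $\tilde x$, with $x$ repelling. Choose a periodic ray of $f$ landing at $x$. By Lemma \ref{stable}(2), the ray of $g_n$ with the same angle lands at $x_n$. So the ray of $\tilde g_n$ with this angle lands at $h_n(x_n)$. The ray of $\tilde f$ with this angle lands at a repelling point, and by Lemma \ref{stable}(1) that point is $\tilde x$.
\qed

\begin{lemma}\label{also Yoccoz}
If $f$ is a Yoccoz polynomial, then so is $\tilde f$.
\end{lemma}

\proof
Take $Q$ from Proposition \ref{separate}(1). Let $\tilde Q$ be the finite set of landing points of those rays of $\tilde f$ whose counterparts for $f$ land in $Q$. It is a union of cycles.

Let $\Lambda$ be any little Julia set of $\tilde f$. It is a continuum in $J(\tilde f)$ containing infinitely many periodic points. Two of these have the form $\tilde x$ and $\tilde y$, for distinct repelling periodic points $x$ and $y$ of $f$. Separate $x$ from $y$ by a cut $\Gamma$ whose vertices eventually land in $Q$. By Lemma \ref{persist}, the continuum $\Lambda$ meets $\tilde\Gamma$, necessarily at a vertex. This vertex eventually lands in $\tilde Q$. Since $\Lambda$ is invariant under an iterate of $\tilde f$, it contains a point of $\tilde Q$. So $\tilde f$ is not infinitely renormalizable, and Lemma \ref{no neutral} completes the proof.
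\qed

\subsection{Proof of Theorem \ref{thm:limits}}
By \S\ref{basins} and Lemmas \ref{no neutral} and \ref{also Yoccoz}, the polynomial $\tilde f$ satisfies the same hypothesis as $f$. We may therefore exchange their roles.

Let $\theta$ and $\theta'$ be two angles, arbitrary in case (1) and rational in case (2). Suppose that the corresponding rays of $f$ land at distinct points. By Proposition \ref{separate}, these points are separated by infinitely many admissible cuts $\Gamma$, no two of which share a ray. The two angles of each $\Gamma$ separate $\theta$ from $\theta'$ on the circle. So $\tilde\Gamma$ separates the rays of $\tilde f$ with angles $\theta$ and $\theta'$. If these rays had a common landing point, it would be a vertex of every $\tilde\Gamma$. It would then be a preperiodic point receiving infinitely many rays, which is impossible.

By symmetry, the rays of angles $\theta$ and $\theta'$ land together for $f$ if and only if they land together for $\tilde f$. This proves (2).

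In case (1), both Julia sets are locally connected, and we have shown that they are quotients of the circle by the same equivalence relation. So the conjugacy $\phi_{\tilde f}^{-1}\circ\phi_f$ extends to a homeomorphism
$$H:X(f)\cup J(f)\to X(\tilde f)\cup J(\tilde f).$$
Neither polynomial has an indifferent cycle, so the bounded Fatou components of each are exactly the components of its attracting basins. For each such component $U$ of $f$, the map $h$ extends to a homeomorphism between the closed Jordan domains $\overline U$ and $\overline{h(U)}$.

Let $p\in\partial U$ be a vertex of an admissible cut $\Gamma$ through $U$. The internal arc of $\tilde\Gamma$ ends at $h(p)$, and the adjacent ray lands at $H(p)$. Since $\tilde\Gamma$ is a closed curve, $h(p)=H(p)$. Such vertices are dense in $\partial U$, so $h=H$ on $\partial U$.

Together, $H$ and $h$ define a bijection of $\C$ which conjugates $f$ to $\tilde f$. It is continuous, because the diameters of the bounded Fatou components of both polynomials tend to zero. It is conformal on the Fatou set and tangent to the identity at infinity, and hence a homeomorphism. This proves (1).
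\qed

\bigskip\section{The local topology of $\cC_d$}

In this section we prove the theorems of the Introduction.

\subsection{Anchored polynomials}

\begin{prop}\label{anchored}
If $f\in\cC_d$ is anchored, then the conclusions of Theorems \ref{thm:lc}, \ref{thm:shape} and \ref{thm:rays} hold at $f$.
\end{prop}

\proof
Given $\eps>0$, take $\delta$ and the maps $r_\eta$ from Proposition \ref{retract}, and write $V=\overline B(f,\delta)$.

Each set $r_\eta(V)$ is a continuum which contains $\cC_d\cap V$ and lies in $B(f,\eps)\cap\{M<\eta\}$. Take a Hausdorff limit of these sets along a sequence $\eta\to0$. The limit is a continuum $N$ with
$$\cC_d\cap V\ \subset\ N\ \subset\ \cC_d\cap\overline B(f,\eps).$$
So $\cC_d$ is locally connected at $f$.

Next let $U$ be a bounded neighborhood of $f$, and choose $\eps$ with $B(f,\eps)\subset U$. Let $O$ be an open set containing $\cC_d\cap\overline U$. By compactness, $\overline U\cap\{M\leq\eta\}\subset O$ for small $\eta$. The inclusion of $\cC_d\cap V$ into $O$ then extends to the map $r_\eta:V\to O$. Since $V$ is a ball, this inclusion is null-homotopic.

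Finally, let $g_n\to f$ and $0<s_n\leq1$. Suppose that $s_n\cdot g_n$ stays outside $B(f,\eps)$ along a subsequence. Follow the path $s\mapsto s\cdot g_n$ downward from $s=1$ until it reaches $\partial B(f,\eps)$. A Hausdorff limit of these paths is a nondegenerate continuum through $f$, consisting of polynomials related to $f$. This contradicts the hypothesis, so $s_n\cdot g_n\to f$.

If a stretching ray $s\mapsto s\cdot g$ converges to $f$ along a sequence $t_n\to0$, apply this to $g_n=t_n\cdot g$. Since $s\cdot g=(s/t_n)\cdot g_n$, the whole part of the ray with $s\leq t_n$ converges to $f$. So the ray lands at $f$.
\qed

\subsection{Proof of Theorems \ref{thm:lc}, \ref{thm:shape} and \ref{thm:rays}}
Let $f$ be a Yoccoz polynomial. By Theorem \ref{thm:limits}(1) and Lemma \ref{finite}, only finitely many polynomials are related to $f$. So $f$ is anchored, and Proposition \ref{anchored} applies.
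\qed

\subsection{Proof of Theorem \ref{thm:dichotomy}}
If $f$ is anchored, the first alternative holds by Proposition \ref{anchored}. Otherwise $f$ lies in a nondegenerate continuum of polynomials related to $f$. By Theorem \ref{thm:limits}(2), this continuum satisfies the second alternative.
\qed

\subsection{Remark: the global case}
The map $r$ in the proof of Proposition \ref{retract} can also be built on a closed ball containing all of $\cC_d$. It fixes $\cC_d$ and sends the ball into $\{M<\eta\}$. So $\cC_d$ is contractible in each of its neighborhoods, which recovers the theorem of Branner--Hubbard and Lavaurs. For this global statement no control of the trajectories is needed. Sections \ref{sec:cuts} and \ref{sec:limits} supply the control which makes the argument local.

\bigskip

\end{document}
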